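\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{QUASISYMMETRIC CLASSIFICATION OF REAL FEIGENBAUM JULIA SETS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to quasisymmetric equivalence, the Julia sets of the real quadratic polynomials which are infinitely renormalizable of bounded type. These Julia sets are all homeomorphic. We prove that two of them are quasisymmetrically equivalent if and only if the polynomials have a common renormalization, with exactly one exception: the period-doubling Julia set is equivalent to no other. The rigidity is local. A quasisymmetric embedding of an open piece of one such Julia set into another is asymptotically conformal at every branch point, and it forces the two sequences of renormalization types to have the same tail.
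\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f(z)=z^2+c$ with $c\in[-2,1/4]$. An interval $I=[-b,b]$ is \emph{periodic} of period $p$ if $I,f(I),\dots,f^{p-1}(I)$ have disjoint interiors and $f^p$ is a unimodal self-map of $I$ with $f^p(\partial I)\subset\partial I$. We call $f$ a \emph{real Feigenbaum polynomial} if it has infinitely many periods $1=p_0<p_1<\cdots$ and the ratios $p_{n+1}/p_n$ are bounded. The return map of period $p_n$ is then hybrid equivalent to a real Feigenbaum polynomial $\RR^nf$, the $n$-th \emph{renormalization} of $f$.

The \emph{combinatorics} of $f$ is the sequence whose $n$-th term records how the intervals of period $p_n$ are permuted inside the interval of period $p_{n-1}$. It determines $f$ \cite{Sul92,MS93}, and $\RR$ acts on it as the shift. We write $f_\infty$ for the \emph{period-doubling} polynomial, for which $p_n=2^n$ and $c=-1.401155\ldots$

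A \emph{dendrite} is a locally connected continuum containing no Jordan curve. The Julia set $J_f$ of a real Feigenbaum polynomial is a dendrite whose branch points have valence four and are dense in every arc (see \S\ref{sec-pre}). All such dendrites are homeomorphic \cite[Theorem 6.2]{CD94}.

An embedding $\phi$ of one planar set into another is \emph{quasisymmetric} (\emph{q.s.} for short) if, for some homeomorphism $\eta$ of $[0,\infty)$,
\[
|x-y|\le t\,|x-z|\quad\Longrightarrow\quad|\phi(x)-\phi(y)|\le\eta(t)\,|\phi(x)-\phi(z)|.
\]
Two sets are \emph{q.s.\,equivalent} if there is a q.s.\ homeomorphism between them. We do not require it to extend to the plane or to respect any dynamics.

The known results on the q.s.\ classification of Julia sets are of three kinds. The first concerns uniformization and invariants. Qiu, Yang and Yin \cite{QYY18} uniformized the Julia sets of escaping McMullen maps by standard models, and Ha\"issinsky and Pilgrim \cite{HP12} separated homeomorphic Julia sets by their conformal dimensions. The second is rigidity. Bonk, Lyubich and Merenkov \cite{BLM16} proved it for postcritically finite carpets; see also \cite{QYZ19}, and \cite{GYZ26} for all postcritically finite McMullen maps. The third is flexibility, which prevails for sets with many cut points: the basilica \cite{LM18,LMM26}, other finitely ramified Julia sets \cite{BF23}, and uniformly branching trees \cite{BM22}.

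For infinitely renormalizable maps little is known. In \cite{QYY18} there are infinitely renormalizable McMullen maps whose Julia sets are q.s.\,equivalent to round carpets. These contain quasiconformal copies of the dendrites $J_f$, whose own geometry was left undetermined. The closest earlier work is Alland's thesis \cite{All}, which studies the q.s.\ self-maps of $J_{f_\infty}$ and shows that there are infinitely many. Topology does not distinguish the sets $J_f$. Neither does the conformal Assouad dimension, since their magnifications at $0$ fill the plane \cite{McM96}. One may therefore ask whether they are all q.s.\,equivalent and, if not, what a complete invariant is. We answer both questions.

\begin{thm}\label{thm-class}
Let $f\ne g$ be real Feigenbaum polynomials. Then $J_f$ and $J_g$ are q.s.\,equivalent if and only if both of the following hold:
\begin{enumerate}
\item $\RR^nf=\RR^mg$ for some $n,m\ge0$;
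\item neither $f$ nor $g$ is the period-doubling polynomial $f_\infty$.
\end{enumerate}
\end{thm}

The necessity of the first condition follows from a stronger, local statement.

\begin{thm}\label{thm-rigid}
Let $f,g$ be real Feigenbaum polynomials, and let $\phi:W\to J_g$ be a q.s.\ embedding of a nonempty relatively open set $W\subset J_f$. Then:
\begin{enumerate}
\item at every branch point $x\in W$, each limit as $r\to0$ of the maps
\[
z\mapsto\frac{\phi(x+rz)-\phi(x)}{\diam\phi(W\cap\D(x,r))}
\]
is a similarity of the whole plane, possibly reversing orientation;
\item $\RR^nf=\RR^mg$ for some $n,m\geq0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-many}
Each q.s.\ class of real Feigenbaum Julia sets is countable. There are continuum many such Julia sets none of which admits a q.s.\ embedding into another. If $f$ and $g$ have constant combinatorics and $J_f$ admits a q.s.\ embedding into $J_g$, then $f=g$.
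\end{cor}

To our knowledge, these are the first results in which the q.s.\ class of a dendrite Julia set determines dynamical data which its topology does not.

The mechanism is as follows. At each branch point of $J_f$, two analytic arcs cross at a right angle. We show that q.s.\ maps preserve these crosses together with their sizes. Magnifying at $0$ gives a quasiconformal map of the plane. Magnifying again, at a point of differentiability, gives a linear map which preserves right angles in many directions and is therefore conformal. Analytic continuation then recovers the order in which the branch points hit $0$, and this order determines the combinatorics.

The double magnification goes back to Mostow, and our use of it is modeled on Schwartz's pattern rigidity \cite{Sch97}. The limits of renormalizations are McMullen's towers \cite{McM96}. Measuring a branch point by its small branches is taken from \cite{BM22}. The construction in \S\ref{sec-prim} follows the method of matching subdivisions used in \cite{DS97,BM22,BF23,LMM26}. The real symmetry and the bound on the combinatorics are both used in an essential way, and we prove nothing about complex parameters or unbounded combinatorics.

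In \S\ref{sec-pre} we estimate the branches of $J_f$. In \S\ref{sec-conf} we prove Theorem \ref{thm-rigid}(1). In \S\ref{sec-ineq} we prove Theorem \ref{thm-rigid}(2) and Corollary \ref{cor-many}, and treat $f_\infty$. In \S\ref{sec-prim} we construct the equivalences and complete the proof of Theorem \ref{thm-class}.

\section{Preliminaries and the geometry of limbs}\label{sec-pre}

Fix a real Feigenbaum polynomial $f$ with $p_{n+1}/p_n\le B$, and put $J=J_f$. The constants $C$, and those implicit in $\lesssim$ and $\asymp$, depend only on the polynomials and on the distortion function $\eta$, unless stated otherwise. We write $\HH^\pm$ for the open upper and lower half-planes, and $\C_T=(\C\setminus\R)\cup T$ for an interval $T$.

\subsection{A priori bounds}

Let $I_n=[-b_n,b_n]$ be the periodic interval of period $p_n$, and let $f_n=f^{p_n}$. Then $I_0=J\cap\R$ and $J\subset\overline\D(0,b_0)$. The orbit of a point of $I_n$ can meet the interior of $I_n$ only at times divisible by $p_n$. We use three known facts.

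\begin{enumerate}
\item[(F1)] (\cite{Sul92}, \cite[Chapter VI]{MS93}) There are uniformly quasiconformal maps $h_n$ of $\C$, fixing $0$ and commuting with complex conjugation, with the following property. For $V_n=h_n^{-1}(\D(0,4))$, the map $f_n$ has a quadratic-like restriction $U_n\to V_n$ with $I_n\subset U_n=-U_n$, which $h_n$ conjugates to $\RR^nf$. We take $h_0=\mathrm{id}$. Moreover, the postcritical set misses $(1+\varepsilon)I_n\setminus I_n$, for some $\varepsilon>0$ independent of $n$.
\item[(F2)] (\cite{LS98,LY97,MS93}) $J$ is a dendrite equal to the filled Julia set, and the iterated preimages of $0$ are dense in $I_0$.
\item[(F3)] (\cite[Chapter 8]{McM96}) As $r\to0$, the sets $r^{-1}J$ converge to $\C$ in the Hausdorff topology on compact sets.
\end{enumerate}

The parameters whose combinatorics is bounded by $B$ form a compact set. By (F1), every sequence of maps $b_n^{-1}f_n(b_nz)$ therefore has a subsequence converging to a quadratic-like map which is conjugate to a real Feigenbaum polynomial. The word \emph{compactness} refers to this fact. In particular, $b_{n+1}/b_n$ stays in a compact subset of $(0,1)$, and $\diam V_n\asymp b_n\asymp\dist(I_n,\partial U_n)$.

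\subsection{Branch points and limbs}

The \emph{skeleton} of $J$ is the increasing union of the finite trees $f^{-k}(I_0)$. It is connected and dense in $J$. Each component of $J\setminus\{x\}$ is open, so it meets the skeleton. Hence every cut point lies in the skeleton, and the branch points of $J$ are those of the trees $f^{-k}(I_0)$. These are exactly the \emph{precritical} points, that is, the points $x$ with $f^k(x)=0$ for some $k\geq0$, and they have valence four. We call $k=k(x)$ the \emph{time} of $x$. The critical points of $f^k$ are the precritical points of time less than $k$.

All critical values of $f^k$ lie in $[c,\infty)$. So every inverse branch of $f^k$ is univalent on $\HH^\pm$ and extends continuously and injectively to the closed half-plane. If $k\geq1$, it maps $\HH^\pm$ into a quadrant. A \emph{tile of depth $m$ for $f_n$} is the image of $\overline{V_n\cap\HH^\pm}$ under an inverse branch of the $m$-th iterate of $f_n:U_n\to V_n$.

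\begin{lema}\label{tiles}
For every $\varepsilon>0$ there is $m_0$ such that, for all $n$, every tile of depth $m\geq m_0$ for $f_n$ has diameter at most $\varepsilon b_n$.
\end{lema}

\begin{proof}
By (F1) it suffices to treat $n=0$, uniformly in the parameter $c$. Each tile of depth $m+1$ lies in a tile of depth $m$. The largest diameter of a tile of depth $m$ is thus decreasing in $m$, and it is continuous in $c$. By Dini's theorem it suffices to show that it tends to zero for each $c$.

If it does not, some nested sequence of tiles shrinks to a nondegenerate continuum $E\subset J$, on which all iterates are injective. But $E$ contains an arc of the skeleton. By (F2), some iterate of this arc contains a real neighborhood of $0$, on which $f$ is not injective.
\end{proof}

Write $J\cap\ii\R=\ii[-a,a]$. For a precritical point $x$, let $\gamma_x$ be the inverse branch of $f^{k(x)}$ with $\gamma_x(0)=x$. Let $t(x)$ be the largest $t\le a$ for which $\gamma_x$ is univalent on $\C_{(-t,t)}$. The \emph{size} and the \emph{cross} of $x$ are
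\[
s(x)=t(x)\,|\gamma_x'(0)|,\qquad X_x=\gamma_x\big((\R\cup\ii\R)\cap\D(0,t(x))\big)\subset J.
\]
The cross has four \emph{arms}, one in each component of $J\setminus\{x\}$.

Let $L^\pm$ be the closure of the component of $J\setminus\{0\}$ containing $\pm\ii a$. It meets $\R$ only at $0$. The sets $L_x^\pm=\gamma_x(L^\pm)$ are the \emph{limbs} with \emph{root} $x$. They are the closures of two of the components of $J\setminus\{x\}$. The arcs $\gamma_x(\pm\ii[0,a])$ are their \emph{spines}. By the description of the skeleton, $J$ consists of $I_0$ and the limbs rooted on $I_0$. Likewise, each limb consists of its spine and the limbs rooted in the interior of that spine.

\begin{lema}\label{sep}
\textup{(a)} If $x\ne y$ are precritical and $k(y)\le k(x)$, then $|x-y|\ge s(x)/4$.

\textup{(b)} Let $x_i$ be real precritical points with $|x_i|=O(b_{n_i})$. Then $k(x_i)/p_{n_i}$ is bounded if and only if $s(x_i)/b_{n_i}$ is bounded away from zero.
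\end{lema}

\begin{proof}
(a) By Koebe's theorem, $f^{k(x)}$ is injective on $\D(x,s(x)/4)$. So it has no critical point and no second zero there.

(b) For a fixed $l$ and $n=\max(n_i-l,0)$ we have $x_i\in I_n$, so $k(x_i)=m_ip_n$ for an integer $m_i$. If $m_i$ is bounded, compactness gives $t(x_i)\gtrsim b_n$ and $|\gamma_{x_i}'(0)|\gtrsim1$. If $m_i\to\infty$, then by Lemma \ref{tiles} the map $f_n^{m_i}$ has a critical point within $o(b_n)$ of $x_i$, and (a) gives $s(x_i)=o(b_n)$.
\end{proof}

\subsection{The size of limbs}

Our aim is to show that $s(x)$, which is defined dynamically, can be read off from the metric space $J$.

\begin{lema}\label{sector}
We have $|\im z|\gtrsim|z|$ for $z\in L^\pm$.
\end{lema}

\begin{proof}
Otherwise there are $z_i\in L^+\setminus\{0\}$ with $\im z_i/|z_i|\to0$, and necessarily $z_i\to0$. We may assume that $z_i/b_{n_i}\to x\in[-1,1]\setminus\{0\}$ and that the rescaled maps $f_{n_i}$ converge to a map $F$. Fix $m$ such that $F^m$ has a critical point strictly between $0$ and $x$, and put $k_i=mp_{n_i}$.

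At $x$ the map $F^m$ is either regular or has a simple critical point. So, after rescaling, $f^{-k_i}(\R)$ cuts a fixed neighborhood of $x$ into two or four sectors, each abutting $\R$. Hence $z_i$ and some real point $x_i$ with $x_i/b_{n_i}\to x$ lie in the same set $u(J\cap H)$, where $u$ is an inverse branch of $f^{k_i}$ on a closed half-plane $H$.

This set is a continuum in the dendrite $J$. It therefore contains the arc from $z_i$ to $x_i$, and in particular the segment $[0,x_i]$. But $f^{k_i}$ is injective on $u(H)$ and is not injective on $[0,x_i]$.
\end{proof}

Let $y_n$ be the zero of $f_n$ in $(0,b_n)$. Fix a closed half-plane $H=\overline{\HH^\pm}$ and put
\[
E_{n,j}=\gamma_{y_n}(\{z\in J\cap H:|z|\ge b_j\}).
\]
For $f_\infty$, the images of half-planes under such branches are studied in \cite{Buf99}.

\begin{lema}\label{central}
There are $l\geq1$ and $\vartheta<1$ such that, for all $n$:

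\textup{(a)} $\gamma_{y_n}(J\cap H)\subset\D(0,Cb_n)$;

\textup{(b)} if $0\le j\le n-l$, then $\dist(E_{n,j},\R)\gtrsim b_n$ and $\diam E_{n,j}\lesssim\vartheta^{n-j}b_n$.
\end{lema}

\begin{proof}
The point $f^{p_{n+1}-p_n}(y_{n+1})$ is a zero of $f_n$ in $I_n$. Hence
\[
\gamma_{y_{n+1}}=v_n\circ(\pm\gamma_{y_n}),
\]
where $v_n$ is the inverse branch of $f^{p_{n+1}-p_n}$ which sends this zero to $y_{n+1}$.

(a) By Lemma \ref{tiles}, choose $N$ so that, for every $n$, each tile of depth at least $2^N$ for $f_n$ which meets $I_{n+1}$ lies in $U_{n+1}$. We claim that $\gamma_{y_{n+N}}(J\cap H)\subset U_n$ for all $n$, which implies (a).

For $n=0$ this holds because $J\subset U_0$. Assume it for $n$. On each half of $V_n$, the map $v_{n+N}$ is an inverse branch of $f_n^m$ with $m=(p_{n+N+1}-p_{n+N})/p_n\ge2^N$. Thus $\gamma_{y_{n+N+1}}(J\cap H)$ lies in a tile of depth $m$ containing $y_{n+N+1}\in I_{n+1}$. This proves the claim.

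(b) Choose $l_0$ with $b_{n-l_0}\ge Cb_n$, where $C$ is the constant in (a). The map $f_n$ is a bounded iterate of $f_{n-l_0}$. By compactness it sends the $\delta b_n$-neighborhood of $I_{n-l_0}$ into $V_{n-l_0}$, for some fixed $\delta>0$. Choose $l$ with $V_{n-l_0}\subset\D(0,b_{n-l})$. For $j\le n-l$, the set $E_{n,j}$ then misses this neighborhood. Together with (a), this gives $\dist(E_{n,j},\R)\ge\delta b_n$.

Consequently each $\pm E_{n,j}/b_n$ lies in a fixed hyperbolic ball of $\HH^+$ or of $\HH^-$. The map $z\mapsto v_n(b_nz)/b_{n+1}$ sends one of these two sets onto $E_{n+1,j}/b_{n+1}$. By the Schwarz lemma it sends the whole ball into a fixed compact subset of a half-plane. It also takes its values in a quadrant. The inclusion of a quadrant in the half-plane contracts the hyperbolic metric by a definite factor over that compact set. So the hyperbolic diameter of $E_{n,j}$ decreases by a factor $\vartheta<1$ each time $n$ increases by one.
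\end{proof}

\begin{prop}\label{limbs}
For every precritical point $x$:

\textup{(a)} $\diam L_x^\pm\lesssim s(x)$;

\textup{(b)} $\diam\gamma_x\big(L^\pm\setminus\D(0,Rt(x))\big)\le\varepsilon(R)s(x)$, where $\varepsilon(R)\to0$ as $R\to\infty$;

\textup{(c)} $\dist(0,L_x^\pm)\gtrsim s(x)$ if $x\ne0$.
\end{prop}

\begin{proof}
Write $t=t(x)$ and $k=k(x)$, and consider $L^+$. Fix $R$. By Lemma \ref{sector}, the set $L^+\cap\overline\D(0,Rt)$ has bounded hyperbolic diameter in $\C_{(-t,t)}$. By Koebe's theorem, $|\gamma_x'|\asymp|\gamma_x'(0)|$ on this set, and its image has diameter $\lesssim s(x)$. If $x\ne0$, the image is also at distance $\gtrsim s(x)$ from the omitted value $0$. This settles the case in which $t$ is bounded below.

Suppose that $t$ is small. Then $\gamma_x$ is singular at a point $e=\pm t$. Thus $e=f^i(0)$ and $f^{k-i}(\gamma_x(e))=0$ for some $1\le i\le k$. Let $b_{n+1}<t\le b_n$. Since $e\in I_n$, the period $p_n$ divides $i$. The arc $f^{k-p_n}(\gamma_x([0,e]))$ is mapped into $V_n$ by $f_n$, and it ends at $f^{i-p_n}(0)\in I_n$. So it lies in $U_n$. Hence $f^{k-p_n}(x)=\pm y_n$, and
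\[
\gamma_x=\gamma\circ(\pm\gamma_{y_n})
\]
for an inverse branch $\gamma$ of $f^{k-p_n}$.

Both $\gamma_x$ and $\gamma_{y_n}$ are univalent on $\C_{(-t,t)}$, and $|\gamma_{y_n}'(0)|\asymp1$ by compactness. Applying Koebe's theorem at $z_1=\ii b_{n-l}$, we obtain $|\gamma'|\asymp|\gamma_x'(0)|$ at the point $\pm\gamma_{y_n}(z_1)$ of $\pm E_{n,n-l}$. The map $\gamma$ is univalent and omits $0$ on the open half-plane containing this set. Lemma \ref{central} and Koebe's theorem now give, for $j\le n-l$,
\[
\diam\gamma(\pm E_{n,j})\lesssim\vartheta^{n-j}s(x),\qquad\dist(0,\gamma(\pm E_{n,j}))\gtrsim s(x).
\]
Together with the first paragraph, this proves all three statements.
\end{proof}

\begin{cor}\label{straight}
Let $x$ be precritical.

\textup{(a)} If three components of $J\setminus\{x\}$ have diameter at least $r$, then $s(x)\gtrsim r$.

\textup{(b)} If $r\le s(x)$, every arc in $J$ which starts at $x$ and has diameter at least $r$ has an initial subarc of diameter $\gtrsim r$ in an arm of $X_x$.
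\end{cor}

\begin{proof}
In (a), one of the three components is a limb. In (b), the arc begins along an arm, since $J$ is a dendrite. Arms have diameter at least $s(x)/4$, so we may assume that the arc leaves the arm at an interior point $y$. Then $y$ is precritical and $k(y)>k(x)$. Since $f^{k(y)}$ maps the arm into $\R$, the rest of the arc lies in a limb rooted at $y$. This limb has diameter $\lesssim s(y)\le4|x-y|$. Hence the subarc from $x$ to $y$ has diameter $\gtrsim r$.
\end{proof}

\section{Asymptotic conformality at the branch points}\label{sec-conf}

Let $\phi:W\to J_g$ be as in Theorem \ref{thm-rigid}. Objects attached to $g$ carry a tilde, except that we keep the symbols $k(\cdot)$, $s(\cdot)$ and $X$.

\subsection{Crosses and linear maps}

\begin{lema}\label{cross}
Let $x$ be precritical, $r\le s(x)$ and $J\cap\D(x,r)\subset W$. Put $\lambda=\diam\phi(J\cap\D(x,r))$. Then $\phi(x)$ is precritical and $s(\phi(x))\gtrsim\lambda$. Moreover, $\phi$ maps initial subarcs of the four arms of $X_x$, of diameter $\gtrsim r$, into the four arms of $X_{\phi(x)}$.
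\end{lema}

\begin{proof}
Each arm contains an initial subarc of diameter $\gtrsim r$ in $\D(x,r)$. The images of these subarcs meet only at $\phi(x)$, and by quasisymmetry they have diameter $\gtrsim\lambda$. Apply Corollary \ref{straight} to $g$, and then use quasisymmetry again.
\end{proof}

\begin{lema}\label{linear}
Let $x_j$ be precritical points with $J\cap\D(x_j,s(x_j))\subset W$, and let $\lambda_j>0$. Suppose that $A$ is an invertible real-linear map such that
\[
\frac{\phi(z)-\phi(x_j)}{\lambda_j}-A\Big(\frac{z-x_j}{s(x_j)}\Big)\longrightarrow0
\]
uniformly for $z\in J\cap\D(x_j,s(x_j))$. Then $A$ is a similarity.
\end{lema}

\begin{proof}
Let $n_j$ be the least index with $V_{n_j}\subset\D(0,t(x_j)/10)$, so that $b_{n_j}\asymp t(x_j)$. Passing to a subsequence, the rescaled maps $f_{n_j}$ converge to a quadratic-like map $F:U\to V$, and
\[
\frac{\gamma_{x_j}(b_{n_j}\zeta)-x_j}{s(x_j)}\longrightarrow\Gamma(\zeta),
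\]
where $\Gamma$ is univalent on $V$. Let $\Sigma=\bigcup_mF^{-m}([-1,1])$ be the skeleton of $F$.

Let $w$ satisfy $F^m(w)=0$. It is the limit of rescaled zeros $w_j$ of $f_{n_j}^m$. The points $x_j^*=\gamma_{x_j}(w_j)$ are precritical, and $s(x_j^*)\gtrsim s(x_j)$ with a constant depending on $w$. Their rescaled crosses converge to the germ of $\Gamma(\Sigma)$ at $\Gamma(w)$ formed by the two arcs through $w$. By Lemma \ref{cross}, $\phi$ maps a definite part of these crosses into the crosses of $\phi(x_j^*)$, whose sizes are $\gtrsim\lambda_j$. By Koebe's theorem the latter, rescaled by $\lambda_j$, subconverge near their centers to a conformal image of the coordinate cross. Therefore $A$ sends the two orthogonal tangent lines of $\Gamma(\Sigma)$ at $\Gamma(w)$ to orthogonal lines.

Suppose that $A$ is not a similarity. Then exactly one pair of orthogonal directions has orthogonal images. After a rotation of $\Gamma$, these are the horizontal and vertical directions. The points $w$ are dense in every arc of $\Sigma$. Hence $(\Gamma'(\zeta)\xi)^4>0$ for every tangent vector $\xi\ne0$ of $\Sigma$ at a point $\zeta$. Since $F(\Sigma)\subset\Sigma$, the holomorphic function
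\[
\Theta=\big((\Gamma'\circ F)\,F'/\Gamma'\big)^4
\]
on $U$ is real on $\Sigma$. At each $w$ it is real along two transversal arcs, so $\Theta'(w)=0$. Infinitely many such $w$ lie in the Julia set of $F$, so $\Theta$ is constant. This is impossible, since $\Theta$ vanishes exactly at $0$.
\end{proof}

\subsection{Magnification at the critical point}

Suppose that $0\in W$ and $\phi(0)=0$. Let $r_i\to0$, and put
\[
\tilde r_i=|\phi(r_i)|,\qquad\phi_i(z)=\phi(r_iz)/\tilde r_i.
\]
These maps are $\eta$-quasisymmetric and normalized at $0$ and $1$. By (F3), a subsequence converges, uniformly on bounded sets, to a q.s.\ embedding $\psi:\C\to\C$. Such a map is a homeomorphism of $\C$, and either $\psi$ or $\overline\psi$ is quasiconformal \cite{Hei01}.

\begin{prop}\label{similar}
Every such limit $\psi$ is a similarity.
\end{prop}

\begin{proof}
For $\varepsilon>0$, let $Z_i^\varepsilon$ be the union of $I_0$ and the spines of all precritical points with $s(x)\ge\varepsilon r_i$, rescaled by $1/r_i$. Put
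\[
Z^\varepsilon=\{z\in\C:\dist(z,Z_i^\varepsilon)\to0\}.
\]
We claim that $Z^\varepsilon$ has zero area. Consider the spines in $Z_i^\varepsilon$ which meet a fixed disk and have root $x\ne0$. By Proposition \ref{limbs}(a,c), both $s(x)$ and $|x|$ are $O(r_i)$. By Lemma \ref{sep}(a), there are boundedly many of them. Along a subsequence, the maps $r_i^{-1}\gamma_x(t(x)\zeta)$ converge on $\C_{(-1,1)}$. By Proposition \ref{limbs}(b), each of these spines then accumulates only on an analytic arc and one further point. The remaining part of $Z_i^\varepsilon$ lies in the coordinate axes. This proves the claim.

Thus almost every $z\in\C$ lies in none of the sets $Z^{1/j}$, and $\psi$ has an invertible derivative $A$ at $z$. Fix such a point $z$, and by (F3) choose $z_i\in J$ with $z_i/r_i\to z$.

Given $j$, there is $\delta>0$ such that $\dist(z_i/r_i,Z_i^{1/j})\ge\delta$ for infinitely many $i$. For such $i$, follow the nested limbs containing $z_i$, starting from $I_0$, until the first one whose root $x$ has $s(x)<r_i/j$. There is one, because $z_i/r_i\notin Z_i^{1/j}$ and only finitely many points have size at least $r_i/j$. Then $x/r_i\in Z_i^{1/j}$, so Proposition \ref{limbs}(a) gives
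\[
\delta r_i\le|z_i-x|\lesssim s(x)<r_i/j.
\]
Put $\sigma=s(x)/r_i$, which is bounded below for fixed $j$. Take $i$ so large that $|z_i/r_i-z|\le\sigma/j$ and that $|\phi_i-\psi|\le\sigma/j$ on the part of $\D(z,1)$ where $\phi_i$ is defined. Set $x_j=x$ and $\lambda_j=\sigma\tilde r_i$.

Differentiability of $\psi$ at $z$ shows that $x_j$, $\lambda_j$ and $A$ satisfy the hypothesis of Lemma \ref{linear}. So $A$ is a similarity. Hence $\psi$ or $\overline\psi$ is $1$-quasiconformal, and therefore affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}(1)]
If $x\in W$ is a branch point, so is $\phi(x)$. Apply Proposition \ref{similar} to $g^{k(\phi(x))}\circ\phi\circ\gamma_x$ near $0$. The two changes of coordinates are conformal, so they alter the limits only by similarities.
\end{proof}

\section{Quasisymmetrically inequivalent Feigenbaum Julia sets}\label{sec-ineq}

We first normalize $\phi$. Take an analytic arc of the skeleton in $W$, and a precritical point $x$ of very large time near its middle. An iterate of $f$ maps the arc into $\R$, so its two halves lie outside the limbs at $x$. Since only finitely many points have size above a given bound, we can choose $x$ with $s(\phi(x))$ as small as we like. The images of the two halves are then too large to lie in the limbs at $\phi(x)$.

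Replace $\phi$ by $\pm g^{k(\phi(x))}\circ\phi\circ\gamma_x$, restricted to a neighborhood of $0$. Two arcs which enter the same component of $J_g\setminus\{0\}$ from $0$ share an initial subarc. So we may assume that
\begin{equation}\label{normal}
\phi(0)=0,\text{ and $\phi$ is real and increasing on a real neighborhood of $0$.}
\end{equation}

\subsection{Towers and the order of times}

Let $n_i\to\infty$ and $r_i\asymp b_{n_i}$. Pass to a subsequence such that, for every $l\ge0$, the ratio $p_{n_i}/p_{n_i-l}$ is eventually constant and $r_i^{-1}f_{n_i-l}(r_iz)$ converges to a quadratic-like map $F_l$. The maps $F_l$ form a tower in the sense of \cite{McM96}.

A \emph{tower iterate} is the limit $F$ of the maps $r_i^{-1}f^{k_i}(r_iz)$, where $k_i=mp_{n_i-l}$ with $m\geq1$ and $l$ fixed. It is an iterate of $F_{l'}$ for every $l'\ge l$, and we consider it on the union of the domains of these iterates. The ranges of the $F_{l'}$ exhaust $\C$. Each $F_{l'}$ is even and has an infinite critical orbit. Consequently:
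\begin{enumerate}
\item[(T1)] $F$ is real-analytic on $\R$, and its zeros and critical points are simple. It is unbounded on $\R$, since it preserves the modulus of the endpoints of arbitrarily large periodic intervals.
\item[(T2)] The critical values of $F$ are real and nonzero, and no two of them are opposite.
\item[(T3)] The inverse branch $\gamma$ at a real zero of $F$ extends continuously to $\overline{\HH^+}$, with values in the domain of $F$. It continues holomorphically across each real point which is not a critical value.
\end{enumerate}

\begin{lema}\label{continue}
Let $F$ and $G$ be tower iterates for $f$ and $g$ with a common real zero $w$. Let $\gamma$ and $\tilde\gamma$ be their inverse branches at $w$. If the germ $\sigma=G\circ\gamma$ at $0$ is odd, then $F$ and $G$ have the same real critical points.
\end{lema}

\begin{proof}
Replacing $G$ by $-G$ preserves (T1)--(T3), so we may assume that $\sigma'(0)>0$. Let $(-\rho,\rho)$ be the largest interval on which $\sigma$ continues analytically with $\sigma'>0$. By analytic continuation along the upper side of this interval, $\gamma=\tilde\gamma\circ\sigma$ on it. Suppose that $\rho<\infty$, and let $\tilde\rho=\sigma(\rho^-)$.

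If $\tilde\rho=\infty$, then $\sigma^{-1}\circ G$ is a bounded real-analytic function on $\R$ which agrees with $F$ near $w$. This contradicts (T1).

So $\tilde\rho<\infty$ and $\gamma(\pm\rho)=\tilde\gamma(\pm\tilde\rho)$. By (T2), one of the points $\pm\rho$ is not a critical value of $F$. By (T3), $\sigma=G\circ\gamma$ continues analytically across that point. Being odd, it continues across both. In the same way, $\sigma^{-1}=F\circ\tilde\gamma$ continues across $\pm\tilde\rho$. Hence $\sigma'(\pm\rho)>0$, which contradicts the choice of $\rho$.

Thus $\rho=\infty$. By analyticity $G=\sigma\circ F$ on all of $\R$, and $\sigma'>0$.
\end{proof}

\begin{prop}\label{order}
Assume \eqref{normal} and fix $R$. The following holds for all large $n$. Let $u,w\in[-Rb_n,Rb_n]$, with $w$ precritical and $k(w)\le Rp_n$. Then $u$ is precritical with $k(u)<k(w)$ if and only if $\phi(u)$ is precritical with $k(\phi(u))<k(\phi(w))$.
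\end{prop}

\begin{proof}
Suppose that there are counterexamples $u_i,w_i$ with $n_i\to\infty$. Clearly $w_i\ne0$. Put $r_i=b_{n_i}$ and $\tilde r_i=\phi(r_i)$, and choose $m_i$ with $\tilde b_{m_i}\asymp\tilde r_i$. We pass to subsequences freely. By Proposition \ref{similar}, the maps $\phi_i$ converge to a similarity $\psi$ fixing $0$ and $1$. So $\psi$ is the identity or complex conjugation.

By Lemmas \ref{sep}(b) and \ref{cross}, we have successively $s(w_i)\gtrsim r_i$, $s(\phi(w_i))\gtrsim\tilde r_i$ and $k(\phi(w_i))\lesssim\tilde p_{m_i}$. Here the constants depend on $R$. Hence $f^{k(w_i)}$ and $g^{k(\phi(w_i))}$, rescaled by $r_i$ and $\tilde r_i$, converge to tower iterates $F$ and $G$. These have the common zero $w=\lim w_i/r_i$.

By Lemma \ref{cross}, near $w$ the map $\psi$ sends $F^{-1}(\R\cup\ii\R)$ into $G^{-1}(\R\cup\ii\R)$. Both sets are symmetric about $\R$, so they coincide near $w$. The germ $\sigma$ therefore preserves both coordinate axes, and so it is odd. By Lemma \ref{continue}, $F$ and $G$ have the same real critical points.

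Suppose that $u_i$ is a critical point of $f^{k(w_i)}$ for infinitely many $i$. Then $u=\lim u_i/r_i$ is critical for $F$, and hence for $G$. So $g^{k(\phi(w_i))}$ has a real critical point $v_i$ with $v_i/\tilde r_i\to u$. Both $v_i$ and $\phi(u_i)$ are precritical of size $\gtrsim\tilde r_i$, and their distance is $o(\tilde r_i)$. By Lemma \ref{sep}(a) they coincide, so $u_i,w_i$ is not a counterexample.

If instead $\phi(u_i)$ is a critical point of $g^{k(\phi(w_i))}$, the same argument gives a critical point $u_i^*$ of $f^{k(w_i)}$ with $\phi(u_i^*)=\phi(u_i)$. Then $u_i=u_i^*$, which is again a contradiction.
\end{proof}

\subsection{Recovering the combinatorics}

Between two real precritical points of equal time there is one of smaller time. So every open subinterval of $I_0$ has a unique precritical point of least time.

Let $\zeta_0>\zeta_1>\cdots$ be the \emph{closest precritical points}: the precritical points $\zeta>0$ such that $(0,\zeta)$ contains none of smaller time. Put $S_j=k(\zeta_j)$. The map $f^{S_{j-1}}$ is monotone on $[0,\zeta_{j-1}]$ and sends $\zeta_j$ to a point $\pm\zeta_{Q(j)}$. Thus
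\[
S_j=S_{j-1}+S_{Q(j)}.
\]
The function $Q$ is the \emph{kneading map}. We use the following standard facts \cite{Bru95}. It determines the kneading sequence. The number $S_k$ is a period of $f$ if and only if $Q(j)\ge k$ for all $j>k$. In that case the corresponding renormalization has kneading map $j\mapsto Q(j+k)-k$.

Each $y_n$ is a closest precritical point, of time $p_n$. All $S_j\ge p_n$ are multiples of $p_n$, and fewer than $B$ of them lie in $[p_n,p_{n+1})$. We take the same bound $B$ for $f$ and $g$.

\begin{proof}[Proof of Theorem \ref{thm-rigid}(2)]
Assume \eqref{normal}. By Proposition \ref{order}, $\phi(\zeta_j)$ is a closest precritical point of $g$ for all large $j$. There is none between $\phi(\zeta_{j+1})$ and $\phi(\zeta_j)$. Indeed, such a point would have smaller time than $\phi(\zeta_{j+1})$. It would then be the image of a point of $(0,\zeta_j)$ of time less than $S_{j+1}$, and no such point exists. So there is an integer $d$ with
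\[
\phi(\zeta_j)=\tilde\zeta_{j+d}\quad\text{for all large }j.
\]

Fix a large $j$, and let $p_n\le S_{j-1}<p_{n+1}$. Put $w_0=\zeta_j$, and let $w_{i+1}$ be the precritical point of least time in $(w_i,\zeta_{j-1})$. Then $f^{S_{j-1}}(w_i)=\pm\zeta_{Q(j)+i}$, so
\[
k(w_i)=S_{j-1}+S_{Q(j)+i}.
\]
Since $p_n\le S_{Q(j)}\le p_{n+1}$, we have $p_{n+1}\le S_{Q(j)+B}<S_{Q(j)+B+1}\le p_{n+B+2}$. The difference of the two middle terms is a multiple of $p_{n+1}$, so it exceeds $S_{j-1}$. Hence
\begin{equation}\label{interlace}
k(\zeta_{Q(j)+B})<k(w_B)<k(\zeta_{Q(j)+B+1}).
\end{equation}

The points $w_0,\dots,w_B$ and those in \eqref{interlace} lie in $I_n$ and have time $O(p_n)$. By Proposition \ref{order}, $\phi$ maps $w_0,\dots,w_B$ to the points defined in the same way for $g$ and the index $j+d$. It also preserves the inequalities \eqref{interlace}. Thus
\[
\tilde S_{Q(j)+d+B}<k(\phi(w_B))<\tilde S_{Q(j)+d+B+1}.
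\]
Comparing this with \eqref{interlace} for $g$, we obtain $\tilde Q(j+d)=Q(j)+d$ for all large $j$.

Now take $k$ large with $S_k=p_n$ for some $n$. Then $\tilde Q(j)\ge k+d$ for all $j>k+d$, so $\tilde S_{k+d}=\tilde p_m$ for some $m$. The polynomials $\RR^nf$ and $\RR^mg$ have the same kneading map, and hence the same combinatorics. By Sullivan's theorem they are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-many}]
Every sequence formed from two given renormalization types is the combinatorics of a real Feigenbaum polynomial. Only countably many sequences share a given tail, and two constant sequences with the same tail are equal. Apply Theorem \ref{thm-rigid}(2).
\end{proof}

\subsection{The period-doubling Julia set}

If $p_n>2p_{n-1}$, the $n$-th renormalization is \emph{primitive}: the closed intervals $f^j(I_n)$, $0\le j<p_n$, are disjoint. In this case the points of $I_0$ whose orbits avoid the interior of $I_n$ form a Cantor set $\Lambda$. On $\Lambda$ the map $f$ is uniformly expanding, and the iterates of $f$ have bounded distortion on any interval as long as its images avoid the interior of $I_n$ \cite[Chapter III]{MS93}. Every real Feigenbaum polynomial other than $f_\infty$ has a primitive renormalization.

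\begin{prop}\label{exception}
If $g\ne f_\infty$, then $J_g$ is not q.s.\,equivalent to $J_{f_\infty}$.
\end{prop}

\begin{proof}
Call a point $z$ of a compact set $E$ \emph{thick} if some Hausdorff limit of $(E-z)/r$, as $r\to0$, has nonempty interior. Rescalings of a q.s.\ map subconverge to an embedding. So, by invariance of domain, q.s.\ homeomorphisms preserve thick points.

Let $\tilde\Lambda$ be the Cantor set of a primitive renormalization of $g$. By expansion, every magnification limit of $J_g$ at a point of $\tilde\Lambda$ is locally a conformal copy of a piece of $J_g$, and so has empty interior. Thus $J_g$ has uncountably many cut points which are not thick.

Now let $f=f_\infty$. Every point of $I_n$ is mapped by an iterate of $f_n$ either into the interior of $I_{n+1}$ or onto a fixed point. So all but countably many $z\in I_0$ enter the interior of every $I_n$. At the first entry we have $z\in\gamma_{x_n}(I_n)$, where $\gamma_{x_n}$ is regular on $I_n$. By (F1), $\gamma_{x_n}$ is univalent on $\C_{(1+\varepsilon)I_n}$. By (F2), the length of $\gamma_{x_n}(I_n)$ tends to zero. Koebe's theorem and (F3) now show that $z$ is thick.

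Every cut point of $J_f$ which is not precritical is mapped into $I_0$ by an iterate that is conformal near it. Hence all but countably many cut points of $J_f$ are thick.
\end{proof}

\section{The primitive case}\label{sec-prim}

\begin{thm}\label{thm-prim}
Suppose that $\RR^nf=\RR^mg$, where $n,m\ge1$, $p_n>2p_{n-1}$ and $\tilde p_m>2\tilde p_{m-1}$. Then $J_f$ and $J_g$ are q.s.\,equivalent.
\end{thm}

In this section the constants may depend on $n$ and $m$. Let $K$ be the Julia set of $f_n:U_n\to V_n$. The map $h=\tilde h_m^{-1}\circ h_n$ conjugates $f_n$ to $g_m$, and it is odd on $K$. Let $\beta$ be the endpoint of $I_n$ fixed by $f_n$. Put $\mu=f_n'(\beta)$ and $\alpha=\log\tilde\mu/\log\mu$. Linearization at $\beta$ gives
\begin{equation}\label{exponent}
|h(z)-h(e)|\asymp|z-e|^\alpha\qquad(z\in K)
\end{equation}
for $e=\pm\beta$. The same holds for the two endpoints $e$ of $K\cap\ii\R$, which $f_n$ maps to $-\beta$.

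\subsection{Matching subdivisions}

The closures of the components of $I_0\setminus\Lambda$ are called \emph{gaps}. They are pairwise disjoint. Each has the form $\gamma_x(I_n)$, where $x$ is its precritical point of least time, and we call $k(x)$ the time of the gap. By (F1), these branches $\gamma_x$ are univalent on the fixed domain $\C_{(1+\varepsilon)I_n}$.

First remove from $I_0$ the interior of the gap containing the critical value $c$. Let $A_0=[-b_0,e_0]$ be the remaining interval on the left. Then repeatedly remove from each remaining interval $A$ the interior of its gap of least time. If that time is $k$, then $f^k$ maps $A$ with bounded distortion onto an interval containing $I_n$ in its interior, with endpoints in a fixed finite set. So the removed gap and the two new intervals all have length $\asymp|A|$.

Let $e$ be an endpoint of a gap $G=\gamma_x(I_n)$, and let $A^0\supset A^1\supset\cdots$ be the intervals ending at $e$. The gaps removed from them are the \emph{records} at $e$: the gaps in $A^0$ which are not separated from $e$ by a gap of smaller time. Apart from boundedly many, they are mapped by $\pm f^{k(x)}$ onto the records at $\beta$. Near $\beta$ the map $f_n$ lowers the time of every gap by $p_n$, so it sends records to records. Let $\nu$ be the number of records in a fundamental interval of $f_n$ at $\beta$. Then
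\[
|A^j|\asymp\mu^{-j/\nu}|G|.
\]

Choose two finite binary trees with the same number of leaves. In the first, the leftmost and rightmost leaves should have depth $2\nu$, and in the second, depth $2\tilde\nu$. After the initial removal, group the binary steps for $f$ according to the first tree, and those for $g$ according to the second. From now on, \emph{interval} means $I_0$ or an interval of the grouped subdivision.

The two grouped subdivisions have the same combinatorics. We obtain order-preserving correspondences $A\mapsto\tilde A$ of intervals and $G\mapsto\tilde G$ of gaps, with $A_0\mapsto\tilde A_0$. The subintervals and gaps produced from $A$ in one step have length $\asymp|A|$, and similarly for $\tilde A$. At an endpoint of a gap, the lengths shrink at the rates $\mu^{-2}$ and $\tilde\mu^{-2}$ per step. Hence
\begin{equation}\label{rate}
|\tilde A|/|\tilde G|\asymp(|A|/|G|)^\alpha\quad\text{whenever $A$ is adjacent to $G$}.
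\end{equation}

\subsection{Construction of the homeomorphism}

The \emph{bead} over a gap $\gamma_x(I_n)$ is the set $\gamma_x(K)$. For an interval $A$, let $\widehat A$ be the union of $A$ and the limbs rooted in $A$. The beads over the gaps removed from $A$ in one step are the \emph{beads of $A$}. The union of $I_n$ and the limbs rooted in it is a compact subset of $\C_{(1+\varepsilon)I_n}$. By Koebe's theorem, $\widehat A$ and the beads of $A$ therefore have diameter $\asymp|A|$.

An arc of the skeleton which starts on $I_0$ can leave the union of $\Lambda$ and the beads only along a spine. So the closure of each component of the rest of $J$ is the part of a limb $L_x^\pm$, with $x$ in a bead, which lies beyond the last point of the spine in that bead. We call this set a \emph{decoration}, and this point its \emph{attaching point}.

The map $f^{k(x)+1}$ sends the decoration homeomorphically onto $Y=\widehat{A_0}$, and its attaching point to $e_0$. The inverse $\tau$ is univalent on the neighborhood $\C\setminus[c,\infty)$ of $Y$, which contains no critical value. The same holds for all compositions of such branches. Up to scaling they are uniformly bi-Lipschitz on $Y$. Their images shrink to points as the time tends to infinity, since every limit of such branches is constant.

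Define $\phi$ on $\Lambda$ by the correspondence of intervals. On the bead over $G=\gamma_x(I_n)$, with $\tilde G=\tilde\gamma_{\tilde x}(\tilde I_m)$, put
\[
\phi=\tilde\gamma_{\tilde x}\circ(\pm h)\circ\gamma_x^{-1},
\]
choosing the sign so that $\phi$ increases on $G$. These maps are uniformly quasisymmetric. Since $h$ is a conjugacy, they send attaching points bijectively to attaching points. This pairs each decoration $\tau(Y)$ with a decoration $\tilde\tau(\tilde Y)$. Extend $\phi$ recursively by
\begin{equation}\label{recursion}
\phi\circ\tau=\tilde\tau\circ\phi\quad\text{on }Y,
\end{equation}
and by continuity to the points lying in infinitely many nested decorations. On both sides, only finitely many of the sets $\widehat A$, the beads, the decorations and their iterated copies exceed any given diameter. So $\phi:J_f\to J_g$ is a homeomorphism, and $\phi(\widehat A)=\widehat{\tilde A}$.

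\subsection{Quasisymmetry}

Suppose that $e\in\Lambda$ separates $z$ from $w$ in $J$, or that $e$ is the attaching point of a decoration which contains $z$ but not $w$. We claim that
\begin{equation}\label{cone}
|z-w|\asymp|z-e|+|e-w|.
\end{equation}
Let $e\in\Lambda$ and $r=|z-e|$. By expansion, some iterate maps $\D(e,2r)$ univalently and with bounded distortion onto a set of definite size. (If $r$ is not small, take the identity.) If $|z-w|/r$ is small enough, local connectivity gives a small arc in $J$ joining the images of $z$ and $w$. This arc lifts to an arc joining $z$ to $w$ and missing $e$, a contradiction. So $|z-w|\gtrsim r$, which is \eqref{cone}. The case of a decoration follows by applying $\tau$ to the case $e=e_0$. The same estimate holds in $J_g$.

For a bead $\kappa$ and $y\in\kappa$, put $\ell_\kappa(y,r)=\diam\phi(\kappa\cap\overline\D(y,r))$. Since $\phi|_\kappa$ is uniformly quasisymmetric and $\kappa$ is connected, this function is doubling in $r$. It changes by a bounded factor when $y$ moves by $O(r)$, and $|\phi(y)-\phi(y')|\asymp\ell_\kappa(y,|y-y'|)$ for $y'\in\kappa$.

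\begin{lema}\label{through}
Let $\kappa$ be a bead of $A$, and let $z,w\in\widehat A$. Suppose that the arc from $z$ to $w$ meets $\kappa$, first at the point $y$. Then $|z-y|\lesssim|z-w|$ and
\[
|\phi(z)-\phi(w)|\asymp\ell_\kappa(y,|z-w|).
\]
\end{lema}

\begin{proof}
We first treat the case $w=y$ and $z\notin\kappa$.

Suppose that $y$ is an endpoint of the gap $G$ under $\kappa$. Let $A'$ be the smallest interval adjacent to $G$ at $y$ with $z\in\widehat{A'}$, or let $A'=A$ if there is none. The far endpoint of the next smaller interval at $y$ separates $z$ from $y$. So \eqref{cone} gives $|z-y|\asymp|A'|$, and likewise $|\phi(z)-\phi(y)|\asymp|\tilde A'|$. By \eqref{rate},
\begin{equation}\label{power}
|\phi(z)-\phi(y)|\asymp|\tilde G|\,\big(|z-y|/|G|\big)^\alpha.
\end{equation}
By \eqref{exponent}, the right side is $\asymp\ell_\kappa(y,|z-y|)$.

Suppose next that $y$ is the attaching point of a decoration $\tau(Y)$ containing $z$. In the charts $\tau$ and $\tilde\tau$, the map $\phi$ has exponent $\alpha$ at $e_0$ on both sides, with uniform constants. On the decoration this follows from \eqref{recursion} and \eqref{power}. On the adjacent part of the spine in $\kappa$, where $\phi$ is a copy of $h$, it follows from \eqref{exponent}. So again $|\phi(z)-\phi(y)|\asymp\ell_\kappa(y,|z-y|)$.

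In general, let $y'$ be the last point of the arc in $\kappa$. By \eqref{cone},
\[
|z-w|\asymp|z-y|+|y-y'|+|y'-w|,
\]
and the same holds for the images. Apply the first case to $z$ and to $w$, and use the properties of $\ell_\kappa$.
\end{proof}

\begin{lema}\label{large}
If $z,w\in\widehat A$ and $|z-w|\ge\delta|A|$, then $|\phi(z)-\phi(w)|\gtrsim|\tilde A|$, with a constant depending on $\delta$.
\end{lema}

\begin{proof}
The smallest interval $A'$ with $z,w\in\widehat{A'}$ is a bounded number of steps below $A$. So $|\tilde A'|\asymp|\tilde A|$. If the arc from $z$ to $w$ meets a bead of $A'$, apply Lemma \ref{through}. Otherwise $z$ and $w$ lie in one decoration $\tau(Y)$ of such a bead. It has diameter $\gtrsim|A|$, so its image has diameter $\gtrsim|\tilde A|$ by Lemma \ref{through}. The points $\tau^{-1}(z)$ and $\tau^{-1}(w)$ are a definite distance apart. Now use \eqref{recursion} and the uniform continuity of $\phi^{-1}$.
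\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-prim}]
Both Julia sets are connected and doubling. By \cite[Theorem 10.19]{Hei01}, it suffices to prove that
\[
|z-w_1|\le|z-w_2|=r\quad\Longrightarrow\quad|\phi(z)-\phi(w_1)|\lesssim|\phi(z)-\phi(w_2)|.
\]
By \eqref{recursion} and the bounded distortion of the compositions of branches $\tau$, we may assume that the three points do not lie in a common decoration. This replaces the hypothesis by $|z-w_1|\lesssim r$, which is all we use. Let $A$ be the smallest interval with $z,w_1,w_2\in\widehat A$.

Suppose that the arc from $z$ to $w_2$ meets a bead $\kappa$ of $A$, first at $y$. By Lemma \ref{through}, $|\phi(z)-\phi(w_2)|\asymp\ell_\kappa(y,r)$ and $|z-y|\lesssim r$. Then also $|w_1-y|\lesssim r$. By the same lemma, both $\phi(z)$ and $\phi(w_1)$ are within $C\ell_\kappa(y,r)$ of $\phi(y)$, as required.

Otherwise $z$ and $w_2$ lie in a common set $P_0$ which does not contain $w_1$. This set is either $\widehat{A'}$ for an interval $A'$ one step below $A$, or a decoration of a bead of $A$. The arc from $z$ to $w_1$ leaves $P_0$ at a point $e$ of a bead $\kappa$ of $A$. By \eqref{cone}, all three points are within $Cr$ of $e$. Hence
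\[
|\phi(z)-\phi(w_1)|\lesssim\ell_\kappa(e,r).
\]
Let $P\subset P_0$ be the smallest set containing $e$, $z$ and $w_2$ which has the form $\widehat{A''}$ in the first case, or $\tau(\widehat{A''})$ if $P_0=\tau(Y)$. As in the proof of Lemma \ref{through}, $\diam P\asymp r$ and $\diam\phi(P)\asymp\ell_\kappa(e,r)$. Lemma \ref{large}, combined with \eqref{recursion} in the second case, gives $|\phi(z)-\phi(w_2)|\gtrsim\ell_\kappa(e,r)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
The two conditions are necessary by Theorem \ref{thm-rigid}(2) and Proposition \ref{exception}. Conversely, assume that they hold.

If the common tail of the two combinatorics contains a term which is not a period doubling, choose $n$ and $m$ so that the $n$-th term for $f$ and the $m$-th term for $g$ are this term. Then $\RR^nf=\RR^mg$, and both renormalizations are primitive.

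Otherwise, since $f,g\ne f_\infty$, each of the two sequences has a last term which is not a period doubling. Let $n$ and $m$ be the indices of these terms. Then $\RR^nf=f_\infty=\RR^mg$, and again both renormalizations are primitive. In either case Theorem \ref{thm-prim} applies.
\end{proof}

\end{document}
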